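# Huygens fields in three or more dimensions are Wick polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the Wightman fields in $D\ge 3$ spacetime dimensions whose graded commutators are supported on the light cone. Every such field is a Wick polynomial in generalized free fields. No stress tensor, conformal symmetry or Lorentz covariance is assumed. In particular, every globally conformal invariant Wightman theory is a subtheory of a generalized free theory. We deduce that, in contrast with $D=2$, there are no nonconstant bounded Huygens Bose fields.

## 1. Introduction

A *Huygens field* commutes, or anticommutes, with itself at timelike as well as spacelike separation. Completing work of Baumann [2], Grott and Rehren [5] classified the bounded scalar conformal Huygens fields of odd scaling dimension in $D=2$. They are weighted sums of products of free Fermi fields. This raises two questions.

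1. Do Huygens' principle and positivity force a field to be built from free fields? For $D=4$ this is the central problem of the programme of global conformal invariance (GCI) of Nikolov and Todorov [9].
2. Do bounded Bose fields exist for $D>2$? This was asked by Rehren [11].

The best previous results on the first question that I know of are the following.

* Huygens fields have rational correlation functions [9].
* Noninteracting massless scalar fields in $D=4$ are Wick polynomials, provided their Hilbert space is assumed to be the free Fock space [3].
* GCI scalar fields of dimension $2$ in $D=4$ are sums of Wick bilinears and generalized free fields [8, 7].
* With a stress tensor and higher-spin symmetry, correlators of conserved currents agree with free ones. See Maldacena–Zhiboedov [6] and Alba–Diab [1]. For GCI theories, Stanev [12] obtained this for the stress tensor up to six points and inferred that such theories are free. These works do not construct a free-field representation of the other fields.

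For higher scaling dimensions, Nikolov, Rehren and Todorov [7] found candidate non-free six-point structures, and nontrivial models were expected in [4].

We assume the following.

**(H)** We are given an at most countable family of Bose and Fermi fields on $\mathbb R^D$, closed under adjoints. They are tempered and translation covariant, satisfy the spectrum condition, and have a unique cyclic vacuum $\Omega\in\mathcal H$. All graded commutators vanish at non-lightlike separation.

Write $e=(1,0,\dots,0)$.

**Theorem 1.** *Assume (H) and $D\ge3$. There is a family of generalized free fields satisfying (H), with Fock space $\mathcal F$, and an isometric embedding $\mathcal H\subset\mathcal F$ preserving the vacuum and the translations, under which every given field takes the form*
$$a(x)=c+\sum_{k=1}^{K}\ \sum_{i_1,\dots,i_k}t^{(k)}_{i_1\dots i_k}:\!\varphi^{(k)}_{i_1}\cdots\varphi^{(k)}_{i_k}\!:(x).$$
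*The coefficients are square summable, and the sums converge in all Wightman functions. The degree $K$ is finite. If $\|a(i\epsilon e)\Omega\|=O(\epsilon^{-\Delta})$, then $K\le2\Delta$.*

Conversely, such Wick polynomials are Huygens fields. Infinite sums cannot be avoided, as the weighted s-products of [5] illustrate. Since GCI implies (H) by [9], we obtain:

**Corollary 2.** *In a GCI Wightman theory in $D\ge3$, every field, of any dimension and spin, is a Wick polynomial in generalized free fields.*

We also answer the second question for Huygens fields.

**Theorem 3.** *Assume (H) and $D\geq3$. Suppose $a(f)$ is bounded for every $f\in C_c^\infty$. If $a$ is a Bose field, it is a constant. If it is a Fermi field, it is generalized free.*

Two things are not claimed. The generalized free fields are local, positive and translation covariant, but we do not prove that they can be chosen covariant under further symmetries of the given fields. Rehren's question also remains open without Huygens' principle.

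**Method.** Positivity bounds the number of light cones on which a field can have simultaneous poles (§3). We use this to extract a bilocal field that behaves like a product of two free fields (§§4–5). We adjoin one of its factors to the theory (§6) and repeat until nothing is left (§7).

Section 4 is inspired by the Epstein–Glaser–Jaffe theorem that local fields cannot be positive. Sections 5 and 6 use the Haag–Kastler device of moving a compensating charge to infinity, and a positivity with open labels like Szegedy's [13].

## 2. Rational theories

### 2.1 Geometry

Let $\rho(x)=-(x^0)^2+(x^1)^2+\dots+(x^{D-1})^2$, and put $\rho_{xy}=\rho(x-y)$. Let $\mathcal T=\mathbb R^D+iV_+$ be the forward tube. For $x\in\mathcal T$ we have $|\rho(x)|\ge|\rho(\operatorname{Im}x)|$ and $\rho_{\bar xx}>0$. A *boundary point* is a point whose imaginary part is a nonzero future null vector.

For $D\ge3$ the following hold.

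* The complex cone $\rho=0$ is irreducible and normal, and its real points are Zariski dense.
* Every real spacelike vector is the imaginary part of a complex null vector.
* The pairs $(\bar x,x)$, with $x$ in a nonempty open set of boundary points, are Zariski dense in $\{\rho_{x'x}=0\}$.

"Generic" means outside a proper algebraic subset. We often choose generic points inside such Zariski dense sets.

**Lemma 4.** *Let $\eta$ be a holomorphic Hilbert-space-valued function on a nonempty open subset of a connected complex manifold $U$. Suppose $(\eta(q'),\eta(q))$ extends to $U\times U$, antiholomorphically in $q'$ and holomorphically in $q$. Then $\eta$ extends holomorphically to $U$, with that kernel.*

*Proof.* The squared norms of the Taylor coefficients of $\eta$ are Taylor coefficients of the kernel. By Cauchy's estimates, the Taylor series converges on each coordinate polydisc in $U$. The continuation is single valued because it is determined by its scalar products with the original vectors. ∎

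### 2.2 Theories

A *theory* consists of a $\mathbb Z_2$-graded space of fields of countable dimension, with a unit and an antilinear involution, and multilinear rational functions $\langle a_1(x_1)\cdots a_n(x_n)\rangle$ such that:

1. They are normalized, translation invariant and graded symmetric, and vanish for odd total parity.
2. They become polynomials after multiplication by $\prod_{i<j}\rho_{x_ix_j}^{N(a_i,a_j)}$, where $N(a,b)$ depends only on $a$ and $b$.
3. $\langle A^*A\rangle\ge0$ for every linear combination $A$ of monomials at points of $\mathcal T$. Here $a(x)^*=a^*(\bar x)$, and $*$ reverses products.

Individual fields are taken to have definite parity. An *extension* is a theory with more fields and the same correlation functions for the old ones.

A theory has a separable Hilbert space with unitary translations satisfying the spectrum condition. Let $P_0$ project onto the invariant vectors. The theory is *pure* if $P_0$ has rank one.

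Write $A_t$ for $A$ translated by $te$. Any monomial can be moved into $\pm\mathcal T$ by a complex time translation. Hence the rational function $\langle A_tB\rangle$ has a limit as $t\to\infty$, which is a matrix element of $P_0$. Purity means
$$\lim_{t\to\infty}\langle A_tB\rangle=\langle A\rangle\langle B\rangle .\tag{1}$$

A correlation function is bounded in one variable on $\mathbb R^D+ie$ when the others are fixed in $-\mathcal T$. This bounds the degree of its numerator. Thus *correlation functions with prescribed pole orders lie in a fixed finite-dimensional space.*

Fields satisfying (H) give a pure theory. Rationality and the uniform pole bounds are [9, Theorem 3.1, Remark 3.2, Theorem 4.1], whose proofs use conformal invariance only to obtain Huygens commutativity. Positivity on all of $\mathcal T^n$ follows by applying Lemma 4 to $\prod\rho^N_{x_ix_j}\,a_1(x_1)\cdots a_n(x_n)\Omega$. Conversely, the boundary values of a pure theory are Wightman functions satisfying (H).

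### 2.3 Composites and their poles

A *composite* is a finite sum
$$M(q)=\sum_\alpha r_\alpha(q)\,\partial^\alpha\Big[\prod_{i<j}\rho_{x_ix_j}^N\,a_1(x_1)\cdots a_n(x_n)\Big],$$
or a linear combination of such sums. Here $q=(x_1,\dots,x_n)$ ranges over an irreducible variety of configurations of generically distinct points, and the $r_\alpha$ are rational. We put $M^*(q')=M(\bar q')^*$.

Composites are inserted into correlation functions by applying the indicated operations, and $M=0$ means that all these functions vanish. Their singularities are *internal* poles, coming from the $r_\alpha$, and poles on cones $\rho_{x_iu}=0$ with $u$ an external point. Derivatives and Laurent coefficients of composites are composites.

A meromorphic function has a *joint pole* along transversal divisors $s_1=0,\dots,s_k=0$ if its Laurent expansion at a generic point of their intersection has a term with all $k$ exponents negative. Equivalently, it is not locally a sum of functions each regular along one of the divisors.

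The second description shows that absence of a joint pole survives differentiation, restriction, and taking Laurent coefficients in further transversal variables. So if it holds for all external fields, it holds for external composites. Similarly, a bound on the pole order between two given points that holds for all further inserted fields holds for further inserted composites.

The *order* of a point $x$ of $M$ is the supremum of those $k$ for which some correlation function has a joint pole along $\rho_{xu_1},\dots,\rho_{xu_k}$, with distinct external points $u_i$. The point is *active* if its order is positive, and *linear* if its order is at most one. These terms apply in particular to a single field.

Let $x$ be a point of $M$ and $u$ a point of another composite $S$. Put
$$u=x+v+se,\qquad \rho(v)=0,$$
and move $S$ rigidly with $u$. The coefficient of a negative power of $s$ in $SM$ is an *attachment* of $S$ at $x$. Attachments commute with one another. Each lowers the orders of $x$ and $u$ by at least one.

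A *tree* is a composite built from fields by attachments and translation invariant differential operators. Its configurations are parametrized by one position and by independent null edge vectors.

We record three facts.

**(C1)** *If the active points lie in $\mathcal T$, then $M(q)\Omega$ is a vector, with scalar products given by the correlation functions.* This is clear after translation by $ze$ with $\operatorname{Im}z$ large, and Lemma 4 continues it to $z=0$. Putting all other fields in $-\mathcal T$, we see that $M=0$ if and only if $M\Omega=0$.

**(C2)** *Along a line $q+t\beta$ with real velocities $\beta$, all correlation functions of $M$ are $O(t^N)$, with $N$ depending only on $M$.* Indeed, after translation into the tube, $\|M(q+t\beta)\Omega\|$ grows at most polynomially.

**(C3)** *A composite without active points is unchanged by translations. In a pure theory it is a scalar.* Its correlation functions are bounded polynomials in the translation, so they are constant. Now use (1).

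## 3. Every field has finite order

Let $R$ be a tree with a marked point $x$, and let $x'$ be the corresponding point of $R^*$. The *mirror order* $m(R)$ is the least $m\ge0$ such that $\rho_{x'x}^mR^*R$ has no pole along $\rho_{x'x}$ in any correlation function. Attachments do not increase it.

In a *boundary configuration* of $R$, the marked point is a boundary point and all other points lie in $\mathcal T$. Such configurations exist for every boundary position of $x$. Take the edges at $x$ small, with spacelike imaginary parts pointing from $\operatorname{Im}x$ into $V_+$, and take the remaining edges much smaller.

**Lemma 5.**

(a) *If the marked point is active, then $m(R)\ge1$.*

(b) *The pole of $R_1^*R_2$ between the marked points has order at most $\frac12(m(R_1)+m(R_2))$.*

*Proof.* (a) Suppose $m(R)=0$. By Lemma 4, $R(q)\Omega$ extends holomorphically to a neighbourhood of a generic boundary configuration. Its correlation functions with fields in $-\mathcal T$ are therefore holomorphic there.

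This neighbourhood contains configurations with $\operatorname{Im}x$ spacelike. For these, the cone of $x$ meets $-\mathcal T$. So there is no pole on an open part of the irreducible divisor $\rho_{xu}=0$, and hence none on the whole divisor.

(b) Take boundary configurations with the same marked point and shift them by $i\epsilon e$. Then $\rho_{\bar xx}\asymp\epsilon$. Apply Cauchy–Schwarz to $R_1\Omega$ and $AR_2\Omega$, where $A$ contains the other inserted fields. ∎

**Proposition 6.** *Suppose a vertex $x$ of a tree carries the field $a$ and has order at least $k$.*

(a) *It has a joint pole with $k$ copies of $a^*$.*

(b) *If $\|a(i\epsilon e)\Omega\|=O(\epsilon^{-\Delta})$, then $k\le2\Delta$.*

*In particular, every field has finite order, and its order does not change in extensions.*

*Proof.* Start with a nonzero attachment at $x$ of $k$ fields $S_1,\dots,S_k$. We replace them one at a time.

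At step $i$, let $R_i$ be the tree obtained by making all the current attachments except the $i$-th. Its point $x$ is active, so $m_i=m(R_i)\ge1$. Replace $S_i$ by $R_i^*$, attached through the coefficient of $s_i^{-m_i}$. By the definition of $m_i$, the total attachment is still nonzero.

At the end, for some monomial $A$, the function
$$F=\langle A\,S_1\cdots S_k\,M\rangle$$
has a nonzero coefficient of $\prod s_i^{-m_i}$. Here $M$ is the original tree, $m(S_i)=m_i$, and the marked point $u_i$ of $S_i$ carries $a^*$. This proves (a).

For (b) we may take $M=a$. Choose
$$x=i\epsilon e,\qquad u_i=x+\zeta_i\nu_i+\epsilon\sigma_ie,$$
where the $\nu_i$ are real future null vectors in distinct directions, $\operatorname{Im}\zeta_i<0$, and $\operatorname{Im}\sigma_i<-1$. Arrange that the other points of the $S_i$, and the points of $A$, lie in $-\mathcal T$ even at $\epsilon=0$.

These choices are Zariski dense. For a generic one, the Laurent expansion gives
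$$|F|\ge c\,\epsilon^{-\sum m_i}.$$

Now consider the squared norm of $(AS_1\cdots S_k)^*\Omega$. The only denominators tending to zero are $\rho_{u_i\bar u_i}\asymp\epsilon$. Indeed, for $i\ne j$ the limit of $u_i-\bar u_j$ has timelike imaginary part, and $\rho_{u_iu_j}\to-2\zeta_i\zeta_j\,\nu_i\cdot\nu_j\neq0$. Cauchy–Schwarz therefore gives
$$|F|\le C\,\epsilon^{-\Delta}\,\epsilon^{-\frac12\sum m_i}.$$
Hence $k\le\sum m_i\le2\Delta$.

Finally, by (a) and (C1), the order of $a$ is determined by the correlation functions of $a$ and $a^*$ alone. ∎

## 4. An attachment lowers the mirror order

**Proposition 7.** *Let $m(R)\ge1$, and let $R'$ be an attachment of a field at the marked point of $R$. Then $m(R')<m(R)$.*

*Proof.* Suppose both equal $m$. By Proposition 6, there is a longest sequence of attachments of fields at the marked point that preserves the mirror order. Replace $R$ by the penultimate tree in this sequence. Then some single attachment to $R$ has mirror order $m$, and every double attachment has smaller mirror order. Put
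$$C=\rho_{x'x}^m\,R^*R\,\big|_{\rho_{x'x}=0}.$$
Call $x,x'$ the *roots* of $C$. They are active by the choice of $R$, and linear by Lemma 5(b). The composite $C$ is even and is its own adjoint. For a boundary configuration $q$ of $R$, taking a limit from the tube gives
$$\langle A^*\,C(\bar q,q)\,A\rangle\ge0\qquad\text{for all $A$ in }\mathcal T.\tag{2}$$
We show that these properties are contradictory.

**Step 1: scaling.** Choose a real future null vector $\nu$ such that $C$ is defined, and $x$ remains active, on the subvariety $x-x'\in\mathbb C\nu$. Choose a second future null vector $\nu'$, and put
$$\delta_\epsilon(\zeta\nu+w+z\nu')=\zeta\nu+\epsilon w+\epsilon^2z\nu',\qquad w\perp\nu,\nu'.$$
This map multiplies $\rho$ by $\epsilon^2$, and preserves $\mathcal T$ for $\epsilon>0$.

For a configuration $p$ of $C$, obtain $p^\epsilon$ by applying $\delta_\epsilon$ to the roots and keeping all other edge vectors fixed. Call $p$ *admissible* if its roots lie in $\mathcal T$ and the non-root points of $p^0$ lie in $\mathcal T$. Then $p^\epsilon$ lies in the tube for small $\epsilon>0$.

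Let $s_n$ be the largest order of the pole at $\epsilon=0$ of
$$\langle A\,C(p_1^\epsilon)\cdots C(p_n^\epsilon)\rangle ,$$
over all monomials $A$ and generic $p_i$. Zeros count negatively. The uniform pole bounds give $s_n<\infty$, and clearly $s_1\le0$.

Apply Cauchy–Schwarz for the form (2) to $A$ and $C(p^\epsilon)$. Then apply ordinary Cauchy–Schwarz with one copy of $C$ on one side and two on the other. This gives
$$2s_2\le s_1+s_3,\qquad 2s_3\le s_2+s_4.\tag{3}$$
We prove that $s_2>0$ and $s_4\le2s_2$. With (3), this yields the contradiction $4s_2\le2s_3\le3s_2$.

**Step 2: $s_2>0$.** Take a generic admissible $p$. The vectors $C(p^0+z\nu')\Omega$, for $\operatorname{Im}z>0$, have a kernel that is a rational function of $z-\bar z'$. If $s_2\le0$, this function is regular at $0$. By Lemma 4 the vectors extend to a disc about $z=0$.

For $\operatorname{Im}z<0$ the root $x$ has spacelike imaginary part. The proof of Lemma 5(a) then shows that $x$ is inactive on the chosen subvariety, a contradiction.

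**Step 3: the leading four-point function.** Let $G(p_1,\dots,p_4)$ be the coefficient of $\epsilon^{-s_4}$ for $A=1$. It is nonzero by Cauchy–Schwarz. It is symmetric in the four copies. On admissible configurations it is a positive kernel, with copies $1,3$ on one side and copies $2,4$ on the other. No root has a joint pole with two roots of other copies.

Put $G(\lambda)=G(p_1^\lambda,p_2^\lambda,p_3,p_4)$. The function
$$\langle C(p_1^{\epsilon\lambda})\,C(p_2^{\epsilon\lambda})\,C(p_3^\epsilon)\,C(p_4^\epsilon)\rangle$$
is meromorphic near $\epsilon=\lambda=0$, with poles only on $\epsilon\lambda=0$. Its pole in $\lambda$ has order at most $s_2$, because copies $3,4$ can be regarded as insertions. This gives the first bound below. The second follows from it by homogeneity and symmetry:
$$G(\lambda)=O(\lambda^{-s_2})\quad(\lambda\to0),\qquad G(\lambda)=O(\lambda^{s_2-s_4})\quad(\lambda\to\infty).\tag{4}$$
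The other poles of $G(\lambda)$ come from cones between a root of copy $1$ or $2$ and a root of copy $3$ or $4$. Call these *cross poles*.

**Step 4: removing the cross poles.** Let $x,y$ now denote the roots of copy $1$, and let $x',y'$ be their mirror images in copy $2$. Let $G_1$ be the restriction of $\rho_{xx'}^nG$ to $\rho_{xx'}=0$, with $n\in\mathbb Z$ chosen to make it finite and nonzero. We claim that $G_1$ has no cross poles at $x$ or $x'$.

If $n\ge1$, this follows from linearity. If $n\le0$, apply the proof of Lemma 5(a) to the positive kernel $G$. It shows that $x$ has no pole with a root of copy $4$. By symmetry it has none with a root of copy $3$. Conjugation gives the same for $x'$.

For a fixed boundary point $x$, with $x'=\bar x$, the function $G_1$ is again a positive kernel in the remaining variables. The cone of $x$ crosses the boundary of $\mathcal T$ at points $y$ whose imaginary parts are not parallel to $\operatorname{Im}x$. So we can repeat the argument for $y$, along the divisor $\rho_{yy'}=0$. The resulting leading coefficient $G_2\ne0$ has no cross poles at all.

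Apply these two operations to $G(\lambda)$, using the unscaled factors $\rho_{xx'}$ and $\rho_{yy'}$. Both divisors are invariant under $\delta_\lambda$, so the bounds (4) persist. The result is a nonzero Laurent polynomial in $\lambda$. Hence $-s_2\le s_2-s_4$. ∎

## 5. A bilocal field with two linear points

Let $\Lambda(x',x)$ be an even composite, and let $d$ be an integer. Introduce labelled symbols $\xi_j,\xi_j^*$ of parity $d$. Consider a monomial in which each label occurs once starred and once unstarred. We evaluate it by reordering with graded signs and replacing $\xi_j^*(x')\xi_j(x)$ by $\Lambda(x',x)$.

**Proposition 8.** *Let $b$ have order at least two in a pure theory. There are $d$ and an even translation covariant composite $\Lambda(x',x)$, with $x',x\in\mathbb C^D$ unconstrained, having the following properties.*

(a) *The points $x',x$ are linear, all other points are inactive, and the only internal pole is along $\rho_{x'x}$.*

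(b) *Let $\Psi$ be a linear combination of monomials in fields, $\Lambda$'s and symbols, at points of $\mathcal T$. If each monomial contains exactly the symbols $\xi_1,\dots,\xi_p,\xi^*_{p+1},\dots,\xi^*_{p+q}$, then $\langle\Psi^*\Psi\rangle\ge0$.*

(c) *Some correlation function containing $\Lambda(x',x)$, one of $b(u),b^*(u)$, and a field at $w$ has a joint pole along $\rho_{ux},\rho_{uw}$.*

*Proof.* Call a composite with two distinguished points *two-sided* if it has a joint pole involving one external field at each of them.

**Step 1: a two-sided tree with linear points.** Let $m$ be the largest mirror order of an attachment of one field to $b$. By Lemma 5(a), $m\ge1$. By Proposition 7, double attachments have mirror order less than $m$.

Let $B(x',x)$ be the attachment of $b^*(x')$ to $b(x)$ given by the coefficient of $s^{-m}$. It is two-sided. By Lemma 5(b), it has no joint pole involving two external fields at one of its points and a third at the other.

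Attach two copies of $b$ at $x'$. This gives finitely many composites, and $x$ is inactive in each. Move $x$ alone along $x=x'+tv$, with $v$ null. All internal poles lie at $t=0$. By (C2), the correlation functions are Laurent polynomials in $t$ with exponents in a fixed finite range. So they are annihilated by a nonzero polynomial $p(\mathcal E)$ in the Euler operator $\mathcal E=(x-x')\cdot\partial_x$.

By Proposition 6(a), $x'$ is linear in $p(\mathcal E)B$. This composite is still two-sided, because $\mathcal E$ is transversal to $\rho_{xu}=0$ and so strictly increases the order of any pole there. Repeating the argument at the other point gives a two-sided tree $\widetilde B$ with both points linear.

**Step 2: freeing the points.** Let $K$ be two-sided with ends $x,y$. Attach a field at $y$ so that $x$ stays active, and apply Lemma 5(a). This shows:

> (*) Some attachment of $K^*$ to $K$, joining their $x$-ends, is two-sided at the two remaining ends.

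Iterating (*) from $\widetilde B$ gives a two-sided path with at least $D$ edges. Its ends $x,y$ are linear. Its inner vertices are inactive, since each is a linear point that has received an attachment.

Restrict $D$ of the edge vectors to the form $t_i\omega_i$, where $\omega_1,\dots,\omega_D$ is a basis of real null vectors, and freeze the other edges. For generic choices the result is still two-sided. The $t_i$ are affine coordinates for $x-y$. Multiply by a polynomial in $x-y$ to clear the internal poles.

We obtain a *bilocal* $L(x,y)$. By this we mean an even, translation covariant, two-sided composite without internal poles, in which $x,y$ are unconstrained and linear. Its other points are inactive and are real affine functions of $x,y$. The proofs of Lemma 5 and (*) apply to bilocals too.

**Step 3: stabilization.** Mark the point $y$, and put $m=m(L)\geq1$. Consider
$$\Gamma(x',x;y',y)=\rho_{y'y}^m\,L^*(x',y')L(x,y)\big|_{\rho_{y'y}=0}.$$
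By linearity, $\Gamma$ has no poles involving $y$ or $y'$. It is therefore a polynomial on the cone $\rho_{y'y}=0$, of bounded degree by (C2). Let $d$ be its total degree in $(y',y)$, and $\Gamma^{\rm top}$ its homogeneous part of that degree. This part is translation covariant in $(x',x)$ alone. By interpolation, each of its coefficients is a finite linear combination of values of $\Gamma$.

Construct another bilocal $L_+$ as follows. Attach $L^*$ at $x$ as in (*). Freeze the position of $L^*$ relative to $x$ at generic real values, and call its free end the new $x$. The only possible internal pole is between the new $x$ and $y$. Its polar part is scalar by linearity and (C3), so subtracting the vacuum expectation value removes it.

The pair $(m,d)$ for $L_+$ is lexicographically at most the pair for $L$. Iterating, we may assume that the two pairs are equal. Then the nonzero composite $\Gamma_+^{\rm top}$ is obtained from $\Gamma^{\rm top}$ by attachments at $x$ and $x'$.

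Thus the point $x$ of $\Gamma^{\rm top}$ has a pole with an end of $L^*$. That end carries $b$ or $b^*$, and already lies on the attachment edge of a copy of $B$ or $B^*$. So (a) and (c) hold for
$$\Lambda(x',x)=\Gamma^{\rm top}(x',x;\bar y_0,y_0),$$
where $y_0$ is a generic boundary point.

**Step 4: positivity.** In each monomial of $\Psi$, put the symbols on the left in the order of their labels. Substitute
$$\xi_j(x)\mapsto L(x,\ \lambda_jy_0+i\epsilon e),\qquad \xi^*_j(x)\mapsto L^*(x,\ -\lambda_j\bar y_0+i\epsilon e).$$
Multiply each substituted factor by $\rho_{\bar y_jy_j}^{m/2}\lambda_j^{-d/2}$, where $y_j$ is its second argument. By (C1), this gives a vector.

Take its squared norm. Let $\epsilon\downarrow0$, and then let each $\lambda_j\to+\infty$. A label of the first kind contributes $\Lambda$. For a label of the second kind, $\Gamma^{\rm top}$ is evaluated at $-(\bar y_0,y_0)$ and contributes $(-1)^d\Lambda$. This is exactly the graded sign for exchanging $\xi_j$ and $\xi_j^*$. The limit is therefore $\langle\Psi^*\Psi\rangle$, which proves (b). ∎

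## 6. Adjoining a free field

**Proposition 9.** *Let $b$ have order at least two in a pure theory $V$. There is a pure extension containing a linear field $\eta$, with $\langle\eta\rangle=0$, such that $b$ has a joint pole with $\eta$ and one further field.*

*Proof.* **Step 1: an extension that need not be pure.** Adjoin fields $\xi,\xi^*$ of parity $d$. Define their correlation functions by summing over all pairings of the $\xi$'s with the $\xi^*$'s, and evaluating each pairing as in §5.

To check positivity, take a linear combination $\Psi$ of monomials in the tube. Define $\Psi_{pq}$ by summing over all partial pairings within $\Psi$ that leave $p$ copies of $\xi$ and $q$ copies of $\xi^*$, and over all labellings of these remaining symbols. Then
$$\langle\Psi^*\Psi\rangle=\sum_{p,q}\frac1{p!\,q!}\langle\Psi_{pq}^*\Psi_{pq}\rangle\ge0 .$$
So this is a theory. By Proposition 8, $\xi$ is linear and has the required joint pole with $b$ or $b^*$. After taking adjoints and renaming $\xi$ if necessary, it has it with $b$.

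**Step 2: making the commutator scalar.** Write $\xi^\#$ for $\xi$ or $\xi^*$. The attachments of $\xi^\#$ to $\xi^\#$ have no active points. By (C2) and (C3), their values span a finite-dimensional space of even, translation invariant composites. Choose a Hermitian basis $z_1,\dots,z_r$. We claim that
$$|\langle z_i^n\rangle|\le C^n\,n!.\tag{5}$$

Expand each $z_i$ in a fixed finite list of attachments. Each resulting term has at most $n!$ pairings. A pairing decomposes into closed loops, and each loop is a composite of $V$ without active points, hence a scalar. It suffices to bound a loop with $l$ factors by $C^l$.

The value of a loop is a polynomial in the position of each factor. It is bounded by Proposition 8(b), so it is independent of these positions.

For even $l$, put the factors alternately in $\mathcal T$ and $-\mathcal T$. The loop then has the form $\langle\Psi'^*\Psi\rangle$ with labelled symbols. The norms $\langle\Psi^*\Psi\rangle$ and $\langle\Psi'^*\Psi'\rangle$ are products of loops of length two. Cauchy–Schwarz gives the required bound. For odd $l\geq3$, treat one adjacent pair as a single factor. This proves (5).

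Nussbaum's theorem [10] says that a positive functional on $\mathbb R[z_1,\dots,z_r]$ with $\sum_n\langle z_i^{2n}\rangle^{-1/2n}=\infty$ for each $i$ is integration against a measure $\mu$. By (5) it applies. Moreover $\mu$ has an exponential moment, so polynomials are dense in $L^2(\mu)$ and $L^4(\mu)$.

Define $\omega_\zeta(A)$, as an element of $L^2(\mu)$, by
$$\langle p(z)A\rangle=\int p(\zeta)\,\omega_\zeta(A)\,d\mu(\zeta).$$
There are countably many correlation functions to consider, each in a finite-dimensional space. Hence, for almost every $\zeta$, the functional $\omega_\zeta$ satisfies all the linear conditions of a theory, and $\xi$ is linear in it. It is also positive for almost every $\zeta$, because $\int|p|^2\omega_\zeta(A^*A)\,d\mu\ge0$ for all polynomials $p$.

Purity of $V$ shows that $\omega_\zeta$ extends $V$. In $\omega_\zeta$, each $z_i$ is the scalar $\zeta_i$. Fix a $\zeta$ for which the required joint pole survives.

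Put $\eta=\partial_0\xi$. The joint pole survives differentiation. Correlation functions containing $\eta(x)$ tend to zero as $x\to\infty$ along $e$.

For correlation functions of $\eta,\eta^*$ alone, the two sides of Wick's recursion have the same poles in $x$, since the polar parts are scalar. Both tend to zero along $e$, so they are equal. Thus $\eta,\eta^*$ generate a pure generalized free theory. We now discard $\xi$.

**Step 3: purity.** Consider all theories on $V\oplus\mathbb C\eta\oplus\mathbb C\eta^*$ that have the same pole bounds as $\omega_\zeta$, agree with it on $V$ and on $\{\eta,\eta^*\}$, and in which $\eta$ is linear. They form a convex set $\mathcal K$.

On an open set of configurations, any monomial has the form $A=\pm A_1^*A_2$. Here $A_1$ is a monomial in $\eta,\eta^*$, $A_2$ is a monomial in $V$, and both lie in $\mathcal T$. Therefore $|\omega(A)|\le\|A_1\Omega\|\|A_2\Omega\|$ uniformly on $\mathcal K$, so $\mathcal K$ is compact. By the Krein–Milman theorem, some extreme point $\omega$ retains the joint pole.

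For even $A$ of this form, put $\omega_A(B)=\lim_t\omega(A_tB)$. This functional satisfies the homogeneous linear conditions of a theory, and $\eta$ is linear in it. Cauchy–Schwarz and purity of the two subtheories give
$$|\omega_A(B^*B)|\le\lim_t\|(A_1)_tB\Omega\|\,\|(A_2)_tB\Omega\|=\|A_1\Omega\|\,\|A_2\Omega\|\,\omega(B^*B).$$
Also, $\omega_A-\omega(A)\omega$ vanishes on both subtheories. So small multiples of its Hermitian real and imaginary parts can be added to or subtracted from $\omega$ without leaving $\mathcal K$. Extremality gives $\omega_A=\omega(A)\omega$.

For odd $A$, graded symmetry gives $\|P_0A\Omega\|^2=-\|P_0A^*\Omega\|^2$, after complex time translations into the tube. Both sides therefore vanish. This proves (1). ∎

## 7. Proof of Theorem 1

### 7.1 The Fock subspace

In a pure theory, let $E$ be the space of linear fields with zero vacuum expectation value. Their mutual polar parts are scalar by (C3). Using (1), the argument of §6, Step 2, shows that they are jointly generalized free.

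Let $P$ project onto their Fock space, and $P_n$ onto its $n$-particle subspace. The *degree* of a field $a$ is the supremum of those $n$ with $P_na(ie)\Omega\ne0$.

A *contraction* of $a$ with $\xi\in E$ is a finite linear combination of attachments of $\xi$ to $a(x)$, with the edge vectors frozen. The point of $\xi$ is then inactive. By (C1), a contraction is a field that can be adjoined without changing the Hilbert space. Its pole order with any other field is bounded by that of $a$. A nonzero contraction has smaller order than $a$. We adjoin contractions whenever they are needed.

**Lemma 10.** *Let $\xi^-$ be the annihilation part of $\xi\in E$. The vectors $\xi^-(y)Pa(ie)\Omega$, for $y\in-\mathcal T$, span the same space as the vectors $Pb(ie)\Omega$, for contractions $b$ of $a$ with $\xi$.*

*Proof.* Consider the functions
$$y\mapsto\langle:\!\xi_1\cdots\xi_n\,\xi(y)\!:\,a(ie)\rangle .$$
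Their only pole is along $\rho(y-ie)=0$, it has order at most $N(\xi,a)$, and they tend to zero along $e$. So they lie in one finite-dimensional space containing no nonzero polynomial. The dual of this space is spanned by evaluations at points $y$, and also by negative Laurent coefficients. ∎

The identity holds in each particle number separately. In particular, the degree of a field is at most its order, so it is finite.

### 7.2 Saturation

Linear fields stay linear in extensions, by Proposition 6. Hence the Fock subspace can only grow.

Starting from the given theory, construct pure theories $W_1\subset W_2\subset\cdots$ as follows. At stage $n$, take a vector $\Psi_n$ in the Hilbert space of $W_n$. Choose $W_{n+1}$ so that $\|P\Psi_n\|$ is within $1/n$ of its supremum over all pure extensions of $W_n$. Arrange that every member of a countable dense subset of each stage's Hilbert space is used infinitely often.

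The union $W$ is pure and *saturated*: no pure extension changes $P\Psi$ for any vector $\Psi$ of $W$. Adjoining fields without changing the Hilbert space preserves this property.

**Claim.** *In $W$, a field of degree at most one is linear.*

Suppose $b$ has order at least two. By Proposition 9, in some pure extension it has an active contraction. This contraction has smaller order. Repeating, we reach after $j\ge1$ steps a field of order exactly one, which has a nonzero one-particle component.

By Lemma 10, $P_{j+1}b(ie)\Omega\ne0$ in the last extension. By saturation, the same holds in $W$. This proves the claim.

### 7.3 Subtracting the top Wick term

Let $a$ be a field of $W$ of degree $k\ge2$. Its $(k-1)$-fold contractions have degree at most one, so they are linear. Let $E_a\subset E$ be their span after subtracting expectation values.

Give $E_a$ the norm $\|\varphi\|=\|\varphi(ie)\Omega\|$, and let $\mathfrak h$ be its closure in the one-particle space. By Lemma 10, every partial scalar product of $P_ka(ie)\Omega$ with $k-1$ one-particle vectors lies in $\mathfrak h$. By graded symmetry,
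$$P_ka(ie)\Omega\in\mathfrak h^{\otimes k}.$$
Choose a homogeneous orthonormal basis $\varphi_i\in E_a$ of $\mathfrak h$. There is a square summable tensor $t$ for which
$$w=\sum t_{i_1\dots i_k}:\!\varphi_{i_1}\cdots\varphi_{i_k}\!:$$
satisfies $w(ie)\Omega=P_ka(ie)\Omega$. We check that $w$ is a field.

All members of $E_a$ inherit the pole bounds of $a$. The two-point functions of these fields and their adjoints therefore lie in one finite-dimensional space.

The function $\langle\varphi^*\varphi\rangle$ is bounded by $\|\varphi\|^2$ on an open set. By finite dimensionality, it is bounded by a constant times $\|\varphi\|^2$ at every fixed non-null separation. Graded symmetry gives the same for $\langle\varphi\varphi^*\rangle$. Cauchy–Schwarz and finite dimensionality then show that all the two-point pairings are bounded forms on $\mathfrak h$.

A Feynman graph without self-contractions is consequently bounded by a constant times the product of the $\ell^2$ norms of its vertex tensors. So products of partial sums of $w$ and $w^*$, at points of $\mathcal T$, converge in norm on $\Omega$.

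Putting all other fields in $-\mathcal T$, we see that all mixed correlation functions converge on an open set. Their pole orders are uniformly bounded, so they converge as rational functions. Thus $w$ can be adjoined without changing the Hilbert space.

The field $a-w$ has degree less than $k$. After finitely many such subtractions we reach a field of degree at most one, which by the claim is a constant plus a member of $E$.

Do this for each of the given fields. They all become Wick polynomials in $E$, so $\mathcal H$ lies in the Fock space of $E$. The degree is at most $2\Delta$ by Proposition 6. Taking boundary values proves Theorem 1. ∎

## 8. Proof of Theorem 3

We may assume that $a$ and the test functions are Hermitian. We work in the Fock space of Theorem 1.

**Boundedness on Fock space.** Let $B$ be a polynomial in fields localized spacelike to $\operatorname{supp}f$. For even $n$,
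$$\|a(f)^nB\Omega\|^2\le\|a(f)^{2n}\Omega\|\,\|B^*B\Omega\|.$$
Iterated Cauchy–Schwarz gives $\|a(f)B\Omega\|\le\|a(f)|_{\mathcal H}\|\,\|B\Omega\|$. These vectors are dense by the Reeh–Schlieder theorem, so $a(f)$ is bounded on $\mathcal F$.

**Reduction to a Fermi bilinear.** For Hermitian $\xi\in E$, the graded commutator has the form
$$[\xi(g),a(f)]_\pm=\sum_ja_j\big(f\cdot(\Delta_j*g)\big).$$
Here the $a_j$ form a basis of the contractions of $a$ with $\xi$, and the $\Delta_j$ are linearly independent distributions, namely the discontinuities of the polar parts.

Choose test functions $g_l$ making the matrix $(\Delta_j*g_l)(x)$ invertible near a given point. A partition of unity then expresses every $a_j(f)$ as a finite sum of such commutators.

If $\xi$ is Fermi, then $\xi(g)$ is bounded, so the $a_j$ are bounded. If $\xi$ is Bose, the matrix elements of $e^{it\xi(g)}a(f)e^{-it\xi(g)}$ between finite-particle vectors are bounded polynomials in $t$. The commutator therefore vanishes, and so do the $a_j$.

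By Lemma 10, $a$ has only Fermi constituents. If its degree is at most one, we are done. Otherwise, repeated contraction produces a bounded Hermitian field
$$q=c+\sum t_{ij}:\!\psi_i\psi_j\!:$$
of degree two, with Fermi fields $\psi_i$. We may take $c=0$.

**No such bilinear is bounded.** Fix a real $f\neq0$ in $C_c^\infty$. The number-preserving part of $q(f)$ is a bounded operator $d\Gamma(T)$, with $T$ self-adjoint. Testing on Slater determinants shows that $T$ is trace class.

On the other hand, its Hilbert–Schmidt norm is
$$\|T\|_2^2=4\int|\hat f(p-p')|^2\,d\sigma(p,p').\tag{6}$$
Here $\sigma\neq0$ is the joint momentum spectral measure of
$$\sum t_{ij}\,\psi_i(x)\Omega\otimes\overline{\psi_j^*(x')\Omega}.$$
It is carried by $(\overline V_+\setminus0)^2$. Its Laplace transform is a finite sum of products of functions of the form (polynomial)$/\rho^N$. Hence $\sigma$ spans a finite-dimensional space under Lorentz transformations and dilations of each variable separately.

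These transformations have two orbits in $\overline V_+\setminus0$: the interior and the cone. On some product of orbits, $\sigma$ therefore has a nonzero real analytic density $h\ge0$ with respect to the standard Lorentz invariant measures. In particular $h>0$ almost everywhere there.

Disintegrate (6) over spacelike $r=p-p'$. Since $D\ge3$, there is a one-parameter group of boosts fixing $r$, and it preserves the fibre measure. Along almost every orbit, $h$ is a nonzero finite sum of real exponentials in the rapidity. Such a sum is not integrable over $\mathbb R$.

Thus almost every fibre integral is infinite. Since $\hat f\ne0$ almost everywhere, (6) diverges. This contradicts the trace class property of $T$. ∎

## References

[1] V. Alba, K. Diab, *Constraining conformal field theories with a higher spin symmetry in d=4*, arXiv:1307.8092.

[2] K. Baumann, *Bounded Bose fields in 1+1 dimensions commuting for space and time like distances*, J. Math. Phys. 40 (1999) 1719.

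[3] K. Baumann, *All massless, scalar fields with trivial S-matrix are Wick-polynomials*, Commun. Math. Phys. 86 (1982) 247.

[4] M. Bischoff, D. Meise, K.-H. Rehren, I. Wagner, *Conformal quantum field theory in various dimensions*, arXiv:0908.3391.

[5] M. Grott, K.-H. Rehren, *On a class of bounded quantum fields*, arXiv:math-ph/0007012.

[6] J. Maldacena, A. Zhiboedov, *Constraining conformal field theories with a higher spin symmetry*, arXiv:1112.1016.

[7] N. M. Nikolov, K.-H. Rehren, I. Todorov, *Harmonic bilocal fields generated by globally conformal invariant scalar fields*, arXiv:0704.1960.

[8] N. M. Nikolov, Ya. S. Stanev, I. T. Todorov, *Four dimensional CFT models with rational correlation functions*, J. Phys. A 35 (2002) 2985.

[9] N. M. Nikolov, I. T. Todorov, *Rationality of conformally invariant local correlation functions on compactified Minkowski space*, arXiv:hep-th/0009004.

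[10] A. E. Nussbaum, *Quasi-analytic vectors*, Ark. Mat. 6 (1965) 179.

[11] K.-H. Rehren, *Bounded Bose fields*, Lett. Math. Phys. 40 (1997) 299.

[12] Ya. S. Stanev, *Correlation functions of conserved currents in four dimensional conformal field theory with higher spin symmetry*, arXiv:1312.1467.

[13] B. Szegedy, *Edge coloring models and reflection positivity*, J. Amer. Math. Soc. 20 (2007) 969.
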